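# A Wajnryb-type presentation of Kauffman bracket skein algebras in every genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We present the Kauffman bracket skein algebra, over $\mathbb Q(A)$, of every surface of genus $g\ge2$ with at most two boundary components. The generators are the Humphries curves. Besides commutation and $q$-Serre relations there are only two relations, both independent of $g$, and one more for a closed surface. We deduce that, with at most one boundary component, the skein algebra is obtained by gluing the algebras of one-holed tori and four-holed spheres. We also give a quadratic presentation by simple closed curves, valid for every surface over every coefficient ring.

## 1. Introduction

Let $\mathcal S(\Sigma)$ be the Kauffman bracket skein algebra of a compact oriented surface $\Sigma=\Sigma_{g,n}$. Describing its structure is Problem 1.92(J) in Kirby's list [Ki]. Generators have long been known, so the problem is to find the relations.

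Cooke [C1] used presentations for $\Sigma_{0,4}$ and $\Sigma_{1,1}$ to identify three quantisations of the character variety: factorisation homology, the skein algebra, and the quantum Teichmüller algebra of Teschner and Vartanov [TV]. The first two agree in general [C2]. The third is built from local relations on these two surfaces, so comparing with it is again a presentation problem.

**Previous results.**

- Explicit presentations are known for small surfaces [BP, CL]. For the closed genus two surface there is one with 15 generators and 106 relations ([Ar], with [CS]).
- The best general theorem is Chen's [Ch]. When $A^2+A^{-2}$ is invertible, the relations among cubically many generators follow from those of degree at most six. These relations are not listed.
- Santharoubane [San] proved that the Humphries curves generate and conjectured a presentation. Guu [G] disproved the conjecture for $g\ge3$, and noted that no compact presentation was known in that range.
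- Sarafannikov [Sar] gave a computer-assisted presentation of the genus two DAHA by tori and spheres. It excludes the parameter value that gives the skein algebra.

**New results.** Let $K=\mathbb Q(A)$, $\tau=A^2+A^{-2}$, $\kappa=A^2-A^{-2}$, and
$$u*v=\frac{Auv-A^{-1}vu}{\kappa},\qquad S(u,v)=u^2v-\tau uvu+vu^2+\kappa^2v .$$

Let $g\ge2$, $n\in\{1,2\}$ and $m=2g+n$. The surface $\Sigma_{g,n}$ is a regular neighbourhood of a chain of curves $c_1,\dots,c_{m-1}$. Let $c_0,c_0'$ be the boundary curves of a neighbourhood $Y$ of $c_1\cup c_2\cup c_3$. The intersection graph of $c_0,\dots,c_{m-1}$ is the path $1,\dots,m-1$ with the vertex $0$ joined to $4$.

Let $U$ be the $K$-algebra with generators $x_0,\dots,x_{m-1}$ and relations
$$S(x_i,x_j)=0\quad(i,j\text{ adjacent}),\qquad x_ix_j=x_jx_i\quad(\text{otherwise}).$$
Let $T_i$ be the substitution that sends $x_j$ to $x_i*x_j$ for $j$ adjacent to $i$ and fixes the other generators. Put
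$$x_{13}=x_2*x_1,\qquad x_{24}=x_3*x_2,\qquad x_{14}=x_3*x_{13},$$
$$\beta(u,v)=(v*u)(u*v)-A^2u^2-A^{-2}v^2+\tau,$$
$$P=x_{13}x_{24}-A^2x_1x_3-A^{-2}x_2x_{14},$$
$$Q=x_3\big((x_{14}*x_1)*x_2\big)-x_1^2-A^{-2}\beta(x_1,x_2)-A^2\beta(x_1,x_{24}),$$
$$W=T_4T_3T_2T_1^2T_2T_3T_4,\qquad x_0'=W(x_0).$$

**Theorem 1.** *Let $g\ge2$ and work over $K$.*

*(a) For $n=1,2$, the map $x_i\mapsto c_i$ identifies $\mathcal S(\Sigma_{g,n})$ with the quotient of $U$ by*
$$x_0+x_0'=P,\qquad x_0x_0'=Q. \tag{R}$$

*(b) The algebra $\mathcal S(\Sigma_{g,0})$ is the quotient of $\mathcal S(\Sigma_{g,1})$ by the single relation*
$$(T_0T_3T_4\cdots T_{2g})^{4g-4}(x_2)=T_1^{2g-2}(x_2). \tag{R$'$}$$

This is a skein analogue of the presentations of mapping class groups by Wajnryb [W] and Matsumoto [M].

To formalise the prescription of Teschner and Vartanov, let $\mathcal A(\Sigma)$ be the $K$-algebra generated by the curves of $\Sigma$, with two kinds of relations. Disjoint curves commute. For every one-holed torus or four-holed sphere $\Sigma'\subset\Sigma$ with non-contractible boundary curves, all relations of $\mathcal S(\Sigma')$ hold.

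**Theorem 2.** *For $g\ge2$ and $n\le1$, the natural map $\mathcal A(\Sigma_{g,n})\to\mathcal S(\Sigma_{g,n})$ is an isomorphism.*

We do not give an explicit finite presentation for $n\ge3$. The following infinite presentation has no restrictions.

**Theorem 3.** *Let $\Sigma$ be any compact oriented surface and $A$ a unit in any commutative ring. Then $\mathcal S(\Sigma)$ is presented by its curves, subject to $ab=ba$ when $i(a,b)=0$ and to*
$$ab=\text{the Kauffman state sum of }a\text{ over }b$$
*in the following cases: $i(a,b)=1$; $i(a,b)=2$; and $i(a,b)=4$ with intersection signs alternating along both curves.*

Sections 2–5 prove Theorem 1(a). We view the character ring as a ring of $SO_4$-invariants and show that (R) implies quantum versions of all the classical relations among scalar products and determinants. The classical picture goes back to Nelson and Regge [NR]; see also [FW]. Sections 6–8 prove the remaining statements. No computer calculation is used.

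## 2. Curves and $SO_4$-invariants

A *curve* is an isotopy class of non-contractible simple closed curves, possibly boundary-parallel. Multicurves form a basis of $\mathcal S(\Sigma)$ over any ring [SW], and a contractible loop equals $-\tau$. At $A=-1$, sending each curve to minus its trace makes multicurves linearly independent functions on $SL_2$-representations [CM]. We write $\Lambda=\mathbb Q[A]_{(A+1)}$ and $h=A+1$.

If $a,b$ meet once, then $ab=A\,t_a(b)+A^{-1}t_a^{-1}(b)$. This fixes the handedness of the Dehn twist $t_a$. It follows that
$$t_a(b)=a*b,\qquad t_a^{-1}(b)=b*a,\qquad S(a,b)=0, \tag{1}$$
the last equation being $(a*b)*a=b$. We write $t_i=t_{c_i}$.

If $a,b$ meet twice in a four-holed sphere, then
$$ab=A^2c+A^{-2}c'+\partial_1\partial_2+\partial_3\partial_4 , \tag{2}$$
where $c,c'$ separate the boundary curves $\partial_1,\partial_2$ from $\partial_3,\partial_4$. The formula for $ba$ has $A$ replaced by $A^{-1}$.

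**The hyperelliptic model.** A neighbourhood of a chain of $m-1$ curves is the double cover of a disc branched at points $p_1,\dots,p_m$, placed in cyclic order on a concentric circle. The chord $p_ip_j$ lifts to a curve $c_{ij}$, and $c_i=c_{i,i+1}$. Choose the direction of numbering so that $t_i$ covers the half twist moving $p_i$ to $p_{i+1}$ along the inner side.

The spokes from the centre to the $p_i$ lift to a spine with two vertices and $m$ edges. The outward rays from the $p_i$ lift to the dual arcs. The *weight* of a multicurve is the vector in $\mathbb N^m$ of its geometric intersection numbers with these arcs.

A representation assigns a matrix $v_i\in SL_2$ to the $i$th edge. The gauge group $SL_2\times SL_2$ acts on $2\times2$ matrices as $SO_4$ for the form $\langle v,w\rangle=\operatorname{tr}(v\bar w)$, where $\bar w$ is the adjugate. At $A=-1$,
$$c_{ij}=-\langle v_i,v_j\rangle,\qquad c_0-c_0'=\Delta(v_1,v_2,v_3,v_4),$$
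where
$$\Delta(a,b,c,d)=\pm\big(\operatorname{tr}(a\bar bc\bar d)-\operatorname{tr}(\bar ab\bar cd)\big).$$

The form $\Delta$ vanishes when two adjacent arguments agree, so it is alternating. Its value on the quaternion basis is $\pm4$. Hence, for four-element index sets $I,J$,
$$\Delta(v_I)\Delta(v_J)=\det\big(\langle v_i,v_j\rangle\big)_{i\in I,\,j\in J}. \tag{3}$$

On a curve avoiding edge $i+1$, the twist $t_i$ simply replaces edge $i$ by edge $i+1$. In particular, $x_{13},x_{24},x_{14}$ map to $c_{13},c_{24},c_{14}$.

**Lemma 2.1.** *The relations (R) hold in the skein algebra, and $x_0'$ maps to $c_0'$.*

*Proof.* The four states of $c_{13}c_{24}$ give
$$c_{13}c_{24}=A^2c_1c_3+A^{-2}c_2c_{14}+c_0+c_0',$$
so $P$ maps to $c_0+c_0'$. Capping $c_0'$ makes $c_3=c_1$. This shows that, for curves $u,v$ meeting once, $\beta(u,v)$ is the boundary of a neighbourhood of $u\cup v$.

Cut $Y$ along $c_1$. The resulting four-holed sphere has boundary $c_1,c_1,c_0,c_0'$. It contains $c_3$, the curve $s=\beta(c_1,c_2)$, and $t_3(s)=\beta(c_1,c_{24})$. It also contains
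$$y=(c_{14}*c_1)*c_2=(t_1t_2)^{-3}(c_3),$$
the image of $c_3$ under a negative half twist about $s$. Formula (2) reads
$$c_3y=A^2t_3(s)+A^{-2}s+c_1^2+c_0c_0',$$
so $Q$ maps to $c_0c_0'$.

By (1), $T_i$ corresponds to $t_i$, so $W$ corresponds to $(t_1t_2t_3t_4)^5(t_1t_2t_3)^{-4}$. The second factor fixes $c_0$. The first acts on curves in the genus two subsurface as the hyperelliptic involution, which exchanges $c_0$ and $c_0'$. ∎

Let $F=U/(\mathrm R)$ and let $\pi:F\to\mathcal S(\Sigma_{g,n})$ be the resulting homomorphism. For later use, note that $P$ has constant term $0$ and $Q$ has constant term $-\tau^2$.

## 3. Braid symmetries

Let $U_k$ be the algebra defined like $U$ for a path with $k$ vertices. It is the nonstandard quantum group $U'_q(\mathfrak{so}_{k+1})$. Put $x_{i,i+1}=x_i$. The following standard relations hold in $U_3$ [NR, IK], for $1\le i<j<k\le4$:
$$\begin{gathered}x_{jk}*x_{ij}=x_{ik},\qquad x_{ij}*x_{ik}=x_{jk},\qquad x_{ik}*x_{jk}=x_{ij},\\ [x_{12},x_{34}]=[x_{14},x_{23}]=0,\qquad [x_{13},x_{24}]=\kappa(x_{12}x_{34}-x_{14}x_{23}).\end{gathered}\tag{4}$$

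The next lemma is known (compare [BP, KP]); we include a short proof.

**Lemma 3.1.** *The maps $U_2\to\mathcal S(\Sigma_{1,1})$ and $U_3\to\mathcal S(\Sigma_{1,2})$ are injective. The $T_i$ are automorphisms of $U$ satisfying the braid relations, and $T_iT_j(x_i)=x_j$ for adjacent $i,j$.*

*Proof.* By (4), the $x_{ij}$ commute modulo $h$, with no increase in word length. By Nakayama's lemma, applied to the $\Lambda$-span of words of bounded length, ordered monomials span. Their images are independent at $A=-1$, because the $\langle v_i,v_j\rangle$ with $i<j\le4$ are algebraically independent on $SL_2^4$.

Each remaining assertion is an identity involving at most three vertices of a tree. It is either trivial or an identity in $U_2$ or $U_3$, where it follows from (1). ∎

Grade $U$ by $H_1(\Sigma_{g,n};\mathbb Z/2)$, with $x_i$ in degree $[c_i]$.

**Lemma 3.2.** *Every homogeneous two-sided ideal of $U$ is stable under all $T_i^{\pm1}$.*

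*Proof.* Put $r_k=zA^{2k}+z^{-1}A^{-2k}$. We first find, for each $N$, a polynomial $f_N\in K[X,X']$ with
$$f_N(r_0,r_k)=A^{-k^2}z^{-k}\qquad(|k|\le N,\ k\equiv N \bmod 2).$$

Use Lagrange interpolation in $X'$ over $K(z)$. Two nodes $r_k,r_l$ collide only at $z=\pm A^{-k-l}$, where their difference has a simple zero, and no three nodes collide. At a collision the ratio of the prescribed values is $(zA^{k+l})^{l-k}=1$, since $l-k$ is even. So the coefficients lie in $K[z^{\pm1}]$. They are invariant under $z\mapsto z^{-1}$, and hence are polynomials in $r_0$.

Now let $w$ be a word containing $l$ letters adjacent to $i$. These letters cut $w$ into $l+1$ blocks, each commuting with $x_i$. Let $X_0,\dots,X_l$ record insertion of $x_i$ into the blocks. Insertion defines a linear map to $U$ from
$$K[X_0,\dots,X_l]\big/\big(X_{j-1}^2-\tau X_{j-1}X_j+X_j^2+\kappa^2\big)_{1\le j\le l}.$$
Under this map, $T_iw$ is the image of $\prod_j(AX_{j-1}-A^{-1}X_j)/\kappa$.

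The displayed ring is free of rank $2^l$ over $K[X_0]$. Its elements are therefore detected by the $2^l$ substitutions $X_j=r_{k_j}$ with $k_0=0$ and $k_j=k_{j-1}\pm1$. Under such a substitution the $j$th factor becomes $A^{-1}(zA^{2k_{j-1}})^{\mp1}$. The product telescopes to $A^{-k_l^2}z^{-k_l}$.

Thus $T_iw=f_N(L,R)w$ whenever $N\ge l$ and $N\equiv l \bmod 2$, where $L,R$ are left and right multiplication by $x_i$. All words of a homogeneous element have the same parity of $l$, so one $N$ serves for all of them. For $T_i^{-1}$, interpolate the inverse values. ∎

The relations (R) are homogeneous, so **the $T_i$ act on $F$**.

Until the end of Section 5 we use only $T_1,\dots,T_{m-1}$. Call $y\in F$

- *$i$-neutral* if $x_iy=yx_i$ and $T_iy=y$;
- *$i$-simple* if $T_iy=x_i*y$ and $T_i^{-1}y=y*x_i$.

The $i$-simple elements form a $T_i$-stable bimodule over the $i$-neutral ones, and they include the generators adjacent to $i$. Let $s_i$ be the transposition of $i$ and $i+1$.

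**Lemma 3.3.** *Suppose that $y$ is $p$-simple and is $i$-neutral for all $i\ne p$. There are elements $y_J$, indexed by the $p$-subsets of $\{1,\dots,m\}$, with $y_{\{1,\dots,p\}}=y$ and the following properties.*

1. *If $J$ contains both or neither of $i,i+1$, then $y_J$ is $i$-neutral.*
2. *If $i\in J$ and $i+1\notin J$, then $y_J$ is $i$-simple and $T_iy_J=y_{s_iJ}$.*

*Proof.* Let $w$ be the shortest permutation taking $\{1,\dots,p\}$ to $J$. Put $y_J=T_wy$, where $T_w$ is the product along a reduced word. The formula $T_iy_J=y_{s_iJ}$ follows.

We prove the rest by induction on the length of $w$. If $w\ne1$, choose $k\notin J$ with $k+1\in J$. In both cases of the lemma, $k\ne i$. If $|k-i|>1$, apply $T_k$ to the assertion for $s_kJ$. Otherwise, record membership in $J$ on the three consecutive indices $\{i,i+1,k,k+1\}$.

For the patterns $010$ and $101$, we have $y_J=x_k*y_{s_kJ}$ with $y_{s_kJ}$ being $i$-neutral. So $y_J$ is $i$-simple.

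For the patterns $011$ and $001$, we have $y_J=T_kT_iy_{s_is_kJ}$ with $y_{s_is_kJ}$ being $k$-neutral. Since $T_kT_i$ sends $x_k$ to $x_i$ and conjugates $T_k$ to $T_i$, the element $y_J$ is $i$-neutral. ∎

Apply the lemma with $p=2$ to $x_1$, and with $p=4$ to
$$d=2x_0-P.$$
The hypotheses hold for $d$. Indeed, $P$ is neutral for $i\le3$ by Lemmas 2.1 and 3.1, and visibly neutral for $i\ge5$. It is $4$-simple because each of its words contains $x_3$ exactly once.

We obtain elements $x_{ij}$ and $d_I$, which we call *letters*. The $T_w$ carry (4) to every set of four indices. In case 2 of the lemma, each letter satisfies
$$y_Jx_i=A^2x_iy_J-A\kappa\,y_{s_iJ},\qquad y_{s_iJ}x_i=A^{-2}x_iy_{s_iJ}+A^{-1}\kappa\,y_J. \tag{5}$$

By Lemma 3.1, $W$ fixes $x_1,x_2,x_3$, and hence fixes $P$. So (R) becomes
$$W(d)=-d,\qquad d^2=P^2-4Q. \tag{6}$$

Write $d_{(j)}=d_{\{1,\dots,5\}\setminus\{j\}}$, so that $d=d_{(5)}$. Put $W_j=T_4\cdots T_jT_j\cdots T_4$ and $W_5=1$. An $i$-simple element satisfies
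$$T_iy=A^{-1}x_iy-A^{-2}T_i^{-1}y=Ayx_i-A^2T_i^{-1}y .$$
Take $i=j$ and $y=d_{(j)}$, and apply $T_4\cdots T_{j+1}$. This gives
$$W_jd=A^{-1}x_{j5}d_{(j)}-A^{-2}W_{j+1}d=A\,d_{(j)}x_{j5}-A^2W_{j+1}d. \tag{7}$$

Since $W_1d=-d$, we obtain
$$(1+A^{-8})d_{(5)}+\sum_{j=1}^4(-1)^{j-1}A^{1-2j}x_{j5}d_{(j)}=0. \tag{8}$$
Expanding the equivalent equation $T_1^{-1}T_2^{-1}T_3^{-1}T_4^{-1}d=-d_{(1)}$ in the same way gives
$$(1+A^8)d_{(1)}-A^7x_{12}d_{(2)}+A^5x_{13}d_{(3)}-A^3x_{14}d_{(4)}+Ax_{15}d_{(5)}=0. \tag{9}$$

## 4. Eliminating products of determinants

Let $B\subset F$ be the subalgebra generated by $x_1,\dots,x_{m-1}$, and let $V=B+\sum_IBd_I$.

**Proposition 4.1.** *$F=V$.*

*Proof.* By Lemma 3.3 and (5), $V$ is a $B$-bimodule stable under the $T_i^{\pm1}$. It contains all the generators of $F$. So it suffices to show that the class $[I,J]$ of $d_Id_J$ in $F/V$ always vanishes.

We use downward induction on $k=|I\cap J|$. For $k=4$, apply $T_w$ to the second equation of (6). Now let $r=4-k\ge1$, and assume that all classes with larger overlap vanish.

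*Step 1: the classes of overlap $k$ vanish together.* Label an index $\mathsf a$, $\mathsf b$, $\mathsf s$ or $\mathsf o$ according as it lies in only the first set, only the second, both, or neither. By Lemma 3.3, exchanging two distinct adjacent labels is effected by $T_i^{\pm1}$, unless the labels are $\mathsf a$ and $\mathsf b$.

Suppose that $i,i+1$ have labels $\mathsf a,\mathsf b$. Then $[I,s_iJ]=0$ by induction, and (5) gives
$$0=[I,s_iJ]\,x_i-A^4x_i\,[I,s_iJ]=-A^3\kappa\,[s_iI,s_iJ]-A\kappa\,[I,J].$$
So this exchange multiplies the class by a nonzero scalar. It is therefore enough to show that one class vanishes.

Take $I=\{1,\dots,4\}$ and $J=\{r+1,\dots,r+4\}$, and put $e=[I,J]$ and $e'=[J,I]$. The classes with labels $\mathsf s^k\mathsf a^r\mathsf b^r$ and $\mathsf s^k\mathsf b^r\mathsf a^r$ are proportional. The same product of $T_i$, moving the $\mathsf s$-block $r$ places to the right, takes them to $e$ and $e'$. Hence $e'=\lambda e$ with $\lambda\in K^\times$.

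*Step 2: two different eigenvalues.* For $j\le r$, the index set of $d_{(j)}$ meets $J$ in $k+1$ elements. So $d_{(j)}d_J$ and $d_Jd_{(j)}$ lie in $V$. Moreover, $W_{r+1}$ fixes $d_J$.

Expand $-d=W_1d$ by $r$ uses of the first formula in (7), and multiply on the right by $d_J$. Do the same with the second formula, multiplying on the left. The results are
$$-e=(-A^{-2})^r\,W_{r+1}e,\qquad -e'=(-A^{2})^r\,W_{r+1}e'.$$
Since $e'=\lambda e$ and $A^{4r}\ne1$, we conclude that $e=0$. ∎

## 5. Proof of Theorem 1(a)

### 5.1. The classical relations

Let $E=\mathbb Q^m$ and
$$C=\operatorname{Sym}(\operatorname{Sym}^2E)\otimes\big(\mathbb Q\oplus{\textstyle\bigwedge^4}E\big).$$
This is the free module on $1$ and the symbols $e_I$, $|I|=4$, over the polynomial ring in the $z_{ij}=z_{ji}$. We call its two summands *even* and *odd*. It is a $GL(E)$-module, with weight spaces $C_\nu$ for $\nu\in\mathbb N^m$. The *degree* of $\nu$ is $\sum\nu_i$.

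By the first fundamental theorem, $z_{ij}\mapsto\langle v_i,v_j\rangle$ and $e_I\mapsto\Delta(v_I)$ map $C$ onto the $SO_4$-invariant polynomials in $m$ vectors. Let $Z$ be the kernel. We need the second fundamental theorem in module form.

**Lemma 5.1.** *The even part of $Z$ is generated by the $5\times5$ minors of $(z_{ij})$. They span an irreducible $GL(E)$-module of highest weight $(2,2,2,2,2)$. The odd part is generated in degree six, where it is irreducible of highest weight $(2,1,1,1,1)$.*

*Proof.* We use the standard decompositions [Pr, Ch. 11] and Pieri's rule. The module $C$ is the multiplicity-free sum of the Schur modules $\mathbb S_\lambda E$ for which $\lambda$ has either no odd rows or exactly four. The invariants are the sum of those with at most four rows. So $Z$ is the sum of those with at least five rows. This gives both irreducibility statements.

It also shows that $Z$ is spanned by products of symbols $z(\cdot,\cdot)$ and at most one $e(\cdot,\cdot,\cdot,\cdot)$, antisymmetrised in five arguments. We may assume that no $z$ contains two of these five. Without $e$, such an expression is a multiple of a minor.

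With $e$, suppose that $j<4$ of the five arguments lie in $e$. Choose another one, $b_0$, and use the degree six relation
$$z(b_0,u)\,e(b_1,\dots,b_4)=\sum_{l=1}^4z(b_l,u)\,e(b_1,\dots,b_0,\dots,b_4),$$
where $b_0$ occupies position $l$. After antisymmetrisation, $j$ of the terms on the right equal minus the left side. The others have $j+1$ antisymmetrised arguments in $e$. Repeating, we reach $j=4$, where the expression is a multiple of a degree six relation. ∎

### 5.2. Reduction modulo $h$

Let $\varepsilon_1,\dots,\varepsilon_m$ be the standard basis of $\mathbb Z^m$, and give the letter $y_J$ the weight $\sum_{j\in J}\varepsilon_j$. Call a word *admissible* if it is a product of letters $x_{ij}$ followed by at most one $d_I$. Write $\mu\preceq\nu$ if $\nu-\mu\in2\mathbb N^m$.

Let $F_\nu\subset F$ be the $\Lambda$-span of the admissible words of weight $\preceq\nu$. Let $\mathcal S_\nu$ be the $\Lambda$-span of the multicurves of weight $\preceq\nu$. Both are finitely generated, and both are zero if $\nu$ has a negative entry. By Section 2, $\pi(F_\nu)\subset\mathcal S_\nu$.

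By (4) there is a well-defined surjection
$$\varphi:C_\nu\to F_\nu/hF_\nu,\qquad z_{ij}\mapsto-x_{ij}\ \ (i<j),\quad z_{ii}\mapsto2,\quad e_I\mapsto d_I .$$
We say that $u\in F_\nu$ *represents* $f\in C_\nu$ if its class is $\varphi(f)$. Let $Z'_\nu$ be the kernel of $\varphi$. Then $Z'=\bigoplus Z'_\nu$ is a $\mathbb Q[z_{ij}]$-submodule of $C$.

A polynomial of multidegree $\nu$ is determined by its restriction to $SL_2^m$. Homogenising with the $\det v_i$ therefore embeds $\mathcal S_\nu/h\mathcal S_\nu$ in the invariants of multidegree $\nu$. Under this embedding, $\pi\varphi$ is the surjection of §5.1. So $Z'\subset Z$. Since $\mathcal S_\nu$ is free, Nakayama's lemma gives
$$\pi(F_\nu)=\mathcal S_\nu,\qquad\text{and}\qquad \pi|_{F_\nu}\text{ is injective}\iff Z'_\nu=Z_\nu. \tag{10}$$

In particular, $\pi$ is surjective. By Proposition 4.1, the $F_\nu$ span $F$ over $K$. They form a directed family within each class of $\nu$ modulo $2$, and different classes have independent images. **It remains to prove that $Z'=Z$.**

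### 5.3. Polarisation

Fix $i$ and put $\alpha=\varepsilon_i-\varepsilon_{i+1}$. Let $D^\pm:C_\nu\to C_{\nu\pm\alpha}$ be the Chevalley operators of $\mathfrak{gl}(E)$. Thus $D^-$ replaces an index $i$ by $i+1$ according to the Leibniz rule, and $D^+$ does the reverse.

**Lemma 5.2.** *If $Z'_{\nu+\alpha}=Z_{\nu+\alpha}$, then $D^-Z'_\nu\subset Z'_{\nu-\alpha}$.*

*Proof.* For $u\in F_\nu$ put
$$\Theta u=\kappa^{-1}\big(ux_i-A^{2(\nu_i-\nu_{i+1})}x_iu\big).$$
We claim that if $u$ represents $f$, then $\Theta u=u^--u^+$, where $u^\pm\in F_{\nu\pm\alpha}$ represents $D^\pm f$.

By $\Lambda$-linearity we may take $u$ to be an admissible word, of weight $\mu$, and $f$ to be a monomial. (If $u=u_0+hu_1$, with $u_0$ the termwise lift of a general $f$, the term $hu_1$ changes $u^\pm$ only by elements of $hF_{\nu\pm\alpha}$.) Put $\nu_i-\mu_i=2a$ and $\nu_{i+1}-\mu_{i+1}=2b$, so that $f$ contains $z_{ii}^az_{i+1,i+1}^b$.

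Move $x_i$ to the left using (5) and neutrality. Two kinds of terms appear in $\Theta u$.

First, there is one term for each letter containing exactly one of $i,i+1$, with that index exchanged. Modulo $h$ its coefficient is $1$ for $i\to i+1$ and $-1$ for $i+1\to i$.

Second, there is the term $x_iu$, with coefficient
$$A^{2(\nu_i-\nu_{i+1})}\left(A^{4b}\,\frac{A^{-4a}-1}{\kappa}+\frac{A^{4b}-1}{\kappa}\right).$$
The first summand is $-a$ modulo $h$. It vanishes unless $a>0$, in which case $x_iu\in F_{\nu-\alpha}$. It accounts for $D^-(z_{ii}^a)$. In the same way, the second summand accounts for $-D^+(z_{i+1,i+1}^b)$.

Finally, $D^-$ and $D^+$ acting on a factor $z_{i,i+1}$ give terms represented by the same shorter word. We add this word to both $u^-$ and $u^+$. This proves the claim.

Now let $f\in Z'_\nu$, so that $u=0$ represents $f$. Then $u^-=u^+$, and
$$\pi(u^+)\in\mathcal S_{\nu-\alpha}\cap\mathcal S_{\nu+\alpha}=\mathcal S_{\nu'},\qquad \nu'=\nu-\varepsilon_i-\varepsilon_{i+1}.$$
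This element vanishes at $A=-1$, because $D^+f\in Z$. By (10) it equals $h\pi(u')$ for some $u'\in F_{\nu'}\subset F_{\nu+\alpha}\cap F_{\nu-\alpha}$. Injectivity on $F_{\nu+\alpha}$ gives $u^-=u^+=hu'$. Hence $D^-f\in Z'$. ∎

### 5.4. Conclusion

*The odd part.* Relation (9) says that $Z'$ contains the nonzero element
$$\sum_{j=1}^5(-1)^{j-1}z_{1j}\,e_{\{1,\dots,5\}\setminus\{j\}}$$
of weight $(2,1,1,1,1)$. This is the highest weight vector of $Z$ in degree six. Every lower weight space is spanned by images of higher ones under the operators $D^-$. Downward induction on the weight, using Lemma 5.2, gives $Z'=Z$ in degree six. By Lemma 5.1, $Z'$ contains the whole odd part of $Z$.

*The principal minor.* Let $G$ be the $K$-span of the $F_\mu$ with $\mu$ supported in $\{1,\dots,5\}$ and $\mu_5\le1$. For these $\mu$ the even part of $Z_\mu$ is zero, so $\pi$ is injective on $G$. By (5), $G$ is stable under left and right multiplication by $x_1,x_2,x_3$. It contains $1,d,x_4,x_4d$ and $dx_4$.

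Substitute $2x_0=P+d$ in $S(x_0,x_4)=0$ and use $d^2=P^2-4Q$. Every term other than $-\tau\,dx_4d$ lies in $G$, so $dx_4d\in G$. Hence $d_{(5)}d=d^2$ and $d_{(4)}d=(x_4*d)d$ lie in $G$. For $j\le3$, the element $d$ commutes with $x_j$, so
$$d_{(j)}d=x_j*(d_{(j+1)}d)\in G .$$

Let $\mu$ be the weight of $d_{(j)}d$. Then $\pi(d_{(j)}d)\in\mathcal S_\mu=\pi(F_\mu)$ and $F_\mu\subset G$. Therefore $d_{(j)}d\in F_\mu$. By (3), it represents the minor of $(z_{ij})$ with rows $\{1,\dots,5\}\setminus\{j\}$ and columns $\{1,\dots,4\}$.

Multiply (8) on the right by $d$ and reduce modulo $h$. The result is the Laplace expansion of $\det(z_{ij})_{i,j\le5}$ along its last column. So this determinant lies in $Z'$.

*The even part.* This determinant is the highest weight vector among the minors. The same induction on weights gives $Z'=Z$ in degree ten. By Lemma 5.1, $Z'=Z$. This proves Theorem 1(a). ∎

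## 6. Closed surfaces

We use two facts about mapping class groups.

- The twists $t_0,\dots,t_{2g}$ generate $\operatorname{Mod}(\Sigma_{g,1})$ (Humphries; see [W]).
- The kernel $N$ of $\operatorname{Mod}(\Sigma_{g,1})\to\operatorname{Mod}(\Sigma_{g,0})$ is normally generated by $\rho=t_1^{2-2g}(t_0t_3t_4\cdots t_{2g})^{4g-4}$ [M, LP].

The second factor of $\rho$ is the square of the Garside element of type $D_{2g-1}$. It commutes with $t_0,t_3,\dots,t_{2g}$. Consequently $\rho$ fixes $c_i$ for every $i\ne2$.

*Proof of Theorem 1(b).* Let $\bar F$ be the quotient of $\mathcal S(\Sigma_{g,1})$ by (R′). It maps onto $\mathcal S(\Sigma_{g,0})$.

The relation (R′) is homogeneous, so $\operatorname{Mod}(\Sigma_{g,1})$ acts on $\bar F$ by Lemma 3.2. The element $\rho$ fixes all the generators of $\bar F$, so $N$ acts trivially. By isotopy extension, two curves that are isotopic in the closed surface are therefore equal in $\bar F$, provided that they are nonseparating or that the capping disc lies on corresponding sides of them.

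Let $\partial$ be the boundary curve and let $z\ne\partial$ be a curve. Since $g\ge2$, there is a four-holed sphere with boundary $\partial,z,x,y$, where $x,y$ are nonseparating. In (2), let $a$ enclose $\partial,x$ and let $b$ enclose $\partial,y$. In $\bar F$ we have $a=x$, $b=y$ and $c=c'=z^\sharp$, where $z^\sharp$ is $z$ slid across the capping disc. So (2) becomes
$$\tau z^\sharp+\partial z=0. \tag{11}$$

For nonseparating $z$ this says $(\partial+\tau)z=0$. Multiply $c_0c_0'=Q$ by $\partial+\tau$. Only the constant term $-\tau^2$ of $Q$ survives, so $\partial=-\tau$. Now (11) gives $z^\sharp=z$ for separating $z$ as well.

Thus the class of a curve in $\bar F$ depends only on its isotopy class in the closed surface. So $\bar F$ is spanned by one lift of each multicurve of $\Sigma_{g,0}$. These lifts map to a basis, which proves the theorem. ∎

## 7. Proof of Theorem 2

Let $\Sigma=\Sigma_{g,n}$ with $g\ge2$ and $n\le1$. By (1) there is a homomorphism $U\to\mathcal A(\Sigma)$ intertwining $T_i$ and $t_i$. Its image $\mathcal A_0$ contains all nonseparating curves. It sends $x_0'$ to $c_0'$, and it respects (R′) when $n=0$. By Theorem 1, it suffices to verify (R) in $\mathcal A(\Sigma)$ and to show that $\mathcal A_0=\mathcal A(\Sigma)$.

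**Step 1: the two-holed torus.** We use the following consequence of the four-holed sphere relations [BP, Thm. 3.1]. For a standard triple of curves meeting pairwise twice, the three sums $\partial_i\partial_j+\partial_k\partial_l$ and the element $\partial_1\partial_2\partial_3\partial_4+\sum\partial_i^2$ are polynomials in the triple.

Apply this in $\mathcal A(Y)$ to the triple $c_3,y,s$ from Lemma 2.1. It shows that $c_1(c_0+c_0')$, $c_0c_0'$ and $(c_0+c_0')^2$ lie in the image of $U_3$. By Lemma 3.1, that image injects into $\mathcal S(Y)$. So these three elements equal $c_1P$, $Q$ and $P^2$. In particular, the second relation of (R) holds.

Put $e=c_0+c_0'-P$. It commutes with $c_0,\dots,c_3$ and is fixed by $t_1,t_2,t_3$. Since $c_1e=0$, we also have $c_2e=c_3e=0$. Hence $Pe=0$, and $(P+e)^2=P^2$ gives $e^2=0$. From $c_0^2=c_0(P+e)-Q$ we then get $ec_0^2=\tau^2e$.

**Step 2: the curve $c_4$ forces $e=0$.** Work in $\mathcal A(\Sigma)$. Each of $c_0,c_0',P$ is killed by $S(c_4,\cdot)$, so
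$$c_4^2e-\tau c_4ec_4+ec_4^2+\kappa^2e=0. \tag{12}$$

Let $v=c_4e$. The equation $S(c_3,c_4)e=0$ gives $(c_3^2+\kappa^2)v=0$. After adjoining $\sqrt{-1}$, split $v$ into eigenvectors $v_\lambda$ for left multiplication by $c_3$, with $\lambda^2=-\kappa^2$. Then $S(c_3,c_4)v_\lambda=0$ reads
$$c_3(c_3-\tau\lambda)c_4v_\lambda=0.$$

So $c_3(c_3^2+\tau^2\kappa^2)$ kills $c_4^2e$. It also kills $e$, and hence by (12) it kills $vc_4$. The coprime polynomial $c_3^2+\kappa^2$ kills $vc_4$ too. Therefore $vc_4=0$.

Using this and $vc_0^2=\tau^2v$, we find in turn:

- $v\,S(c_0,c_4)=0$ gives $vc_0c_4c_0=0$;
- $vc_0\,S(c_0,c_4)=0$ gives $(\tau^2+\kappa^2)vc_0c_4=0$;
- $v\,S(c_4,c_0)=0$ gives $vc_0=0$.

Thus $\tau^2v=vc_0^2=0$, so $c_4e=0$. Reversing all products gives $ec_4=0$. Now (12) gives $e=0$.

**Step 3: generation.** Let $s$ be a separating curve with positive genus on both sides. It occurs as $c$ in an instance of (2) in which $a$, $b$ and all four boundary curves are nonseparating. Computing $A^2ab-A^{-2}ba$ shows that $s\in\mathcal A_0$.

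For the boundary curve $\partial$, the four-holed spheres of Section 6 show that $\partial z\in\mathcal A_0$ for every nonseparating $z$. The relation $c_0c_0'=Q$ shows that $1\in\sum_{i\le3}c_i\mathcal A_0$. Hence $\partial\in\mathcal A_0$. ∎

**Remark.** Theorem 2 fails for $\Sigma_{1,2}$. By the relations of [BP], there is a homomorphism
$$\mathcal A(Y)\to K[c_0,c_0']\big/\big(c_0c_0'+\tau^2,\ (c_0+c_0')^2\big)$$
that sends nonseparating curves to $0$ and non-peripheral separating curves to $\tau$. It sends $e$ to $c_0+c_0'\ne0$.

## 8. Proof of Theorem 3

The surgery on curves used here is that of Lickorish and Luo (see [L]).

Let $H$ be the algebra with the stated presentation. It maps to $\mathcal S(\Sigma)$. Regard a multicurve as the product of its components in $H$, and let $M\subset H$ be the span of the multicurves. Then $M$ maps isomorphically onto $\mathcal S(\Sigma)$. It suffices to prove that $ab\in M$ for all multicurves $a,b$. Whenever this holds, $ab$ equals its state sum.

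We use induction on $N=i(a,b)$, the case $N=0$ being clear. Each state of a product $pq$ meets a multicurve $r$ at most $i(p,r)+i(q,r)$ times. So the inductive hypothesis gives
$$i(p,q)<N\ \text{ and }\ i(p,r)+i(q,r)<N\quad\Longrightarrow\quad pqr\in M. \tag{13}$$

Components of $b$ disjoint from $a$ can be split off. If two components of $b$ meet $a$, then (13) applies. The same holds with the roles of $a,b$ exchanged, by reversing products. So we may assume that $a,b$ are curves in minimal position and that $ab$ is not covered by a defining relation. In particular $N\ge3$.

After exchanging roles if necessary, one of the following holds.

- Two consecutive intersection points along $a$ have the same sign. Put $l=2$, and let $\gamma$ be the subarc of $a$ joining them.
- The signs alternate along $a$, and $N\ge6$. Put $l=3$, and let $\gamma$ be a subarc of $a$ through three consecutive points.

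A regular neighbourhood $X$ of $b\cup\gamma$ is a one-holed torus if $l=2$ and a four-holed sphere if $l=3$. The intersection $a\cap X$ consists of one arc meeting $b$ in $l$ points and $N-l$ arcs meeting $b$ once. There are no bigons. When $l=3$, each arc joins two different boundary circles, because it crosses the separating curve $b$ an odd number of times.

Such arcs, and the non-peripheral curves of $X$, have slopes, which are primitive vectors in $\mathbb Z^2$ up to sign. An arc and a curve meet $|\det|$ times. Two disjoint arcs have $|\det|\le l-1$.

Choose coordinates in which $b=(0,1)$ and the long arc has slope $(l,1)$. Each short arc then has slope $(1,0)$ or $(1,1)$. Let $n_0$ and $n_1$ be their respective numbers, so that $n_0+n_1=N-l$.

Consider the curves $u=(1,0)$, $v=(1,1)$ and $c=(2,1)$ in $X$. They satisfy $i(u,v)\le l-1$ and
$$i(a,u)\le1+n_1<N,\qquad i(a,v)\le l-1+n_0<N,\qquad i(a,c)\le N-2 .$$

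The defining relations express each of $uv$ and $vu$ as a unit times $b$, plus a unit times $c$, plus (when $l=3$) products of two boundary curves of $X$. When $l=3$, each boundary curve meets $a$ at most $N-2$ times. By induction and (13), $a$ times any term other than $b$ lies in $M$. So it suffices to show that $auv\in M$ or $avu\in M$.

If $n_0\ge1$, then $i(a,u)+i(v,u)\le l+n_1<N$, and (13) gives $avu\in M$. If $n_0=0$, then $i(a,v)+i(u,v)\le2l-2<N$, and (13) gives $auv\in M$. ∎

**Remark.** The four-crossing relation cannot be omitted. On $\Sigma_{0,5}$, assign $-\tau$ to the boundary curves and $\tau$ to all other curves; this deforms one of Luo's exceptional trace functions [L]. All relations with at most two crossings hold. But the state sum of a four-crossing pair with alternating signs that fills $\Sigma_{0,5}$ evaluates to $4\tau^4-7\tau^2$ rather than $\tau^2$.
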